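\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[An $L\log\log L$ estimate]{An $L\log\log L$ estimate for rough singular integrals with Hardy space kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every planar singular integral $T_\Om$ with $\Om\in H^1(S^1)$ satisfies a weak type $L\log\log L$ estimate. We also prove that $T_\Om$ is of weak type $(1,1)$ if $\Om$ and its conjugate function belong to $L\log\log L$. Thus Stein's conjecture on $H^1$ kernels holds in the plane up to a double logarithm. Some power of the double logarithm is necessary, and in higher dimensions a power of the first logarithm is necessary.
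\end{abstract}

\maketitle

\section{Introduction}
Let $\Om$ be an integrable function of mean zero on $S^{n-1}$, $n\ge2$. This paper is about the behaviour near $L^1$ of
$$T_\Om f(x)=\text{p.v.}\int_{\R^n}\frac{\Om(y/|y|)}{|y|^n}f(x-y)\,dy.$$

The $L^p$ theory, $1<p<\infty$, goes back to Calder\'on and Zygmund \cite{CZ}, who treated $\Om\in L\log L$. Connett \cite{Co} and Ricci and Weiss \cite{RW} extended it to the larger Hardy space $H^1(S^{n-1})$. This space consists of the $\ell^1$ sums of atoms, an atom being a function of mean zero supported in a cap $B$ and bounded by $1/|B|$. On the circle, $\Om\in H^1$ means that $\Om$ and its conjugate function $\widetilde\Om$ are both integrable (see \cite{CW}).

For $\Om\in L\log L$ the endpoint $p=1$ is well understood. After the planar results of Christ \cite{C}, Hofmann \cite{H}, and Christ and Rubio de Francia \cite{CR}, Seeger \cite{S} proved the weak type $(1,1)$ in every dimension. For bounded $\Om$, Lerner \cite{L} obtained a refinement which implies sparse bounds. The weak type $(1,1)$ of the maximal truncations was recently established by Lai \cite{Lai} (see also \cite{BS}).

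A conjecture attributed to Stein asserts that $T_\Om$ is of weak type $(1,1)$ for every $\Om\in H^1$. It is recorded as open in \cite{CLW}. Single atoms satisfy a uniform estimate, and the difficulty is that $L^{1,\infty}$ is not a normed space. The closest earlier work is by Stefanov \cite{St}, who proved the conjecture on the circle for sums of suitably equidistributed atoms. For general $\Om\in H^1$, the best substitute known to us comes from summing the $L^p$ bounds for atoms and extrapolating. It requires $f\in L\log L$.

Our main result says that in the plane the conjecture becomes true after inserting a double logarithm, either on the side of $f$ or on the side of $\Om$.

\begin{theorem}\label{main} Let $n=2$.
\begin{enumerate}
\item[(i)] If $\|\Om\|_{H^1(S^1)}\le1$, then for all $f\in L^2$ and $\alpha>0$,
\begin{equation}\label{loglog}
|\{|T_\Om f|>\alpha\}|\le C\int_{\R^2}\frac{|f|}{\alpha}\log\log\Big(e^e+\frac{|f|}{\alpha}\Big)dx.
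\end{equation}
\item[(ii)] If $\Om$ and $\widetilde\Om$ belong to $L\log\log L(S^1)$, then $T_\Om$ is of weak type $(1,1)$.
\end{enumerate}
\end{theorem}

Estimates of the form \eqref{loglog} were found by Seeger, Tao and Wright \cite{STW} for singular Radon transforms, where they depend on curvature. Our proof depends on orthogonality between disjoint planar sectors.

The next theorem shows that the double logarithm is the correct scale in the plane, and that nothing similar holds in higher dimensions.

\begin{theorem}\label{lower} Consider the inequality
\begin{equation}\label{phi}
|\{|T_\Om f|>\alpha\}|\le C\int_{\R^n}\frac{|f|}{\alpha}\,\Psi\Big(\frac{|f|}{\alpha}\Big)^\beta dx\qquad(\alpha>0)
\end{equation}
for bounded compactly supported $f$.
\begin{enumerate}
\item[(i)] Let $n=2$ and $\Psi(t)=\log\log(e^e+t)$. There is $\Om\in H^1(S^1)$ for which \eqref{phi} fails for every $0\le\beta<1/2$ and every $C$.
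\item[(ii)] Let $n\ge3$ and $\Psi(t)=\log(e+t)$. There is $\Om\in H^1(S^{n-1})$ for which \eqref{phi} fails for every $0\le\beta<1/6$ and every $C$.
\end{enumerate}
\end{theorem}

The case $\beta=0$ shows that the conjecture in its original form is false. We do not determine the optimal power $\beta$. In the plane our results place it between $1/2$ and $1$.

Theorem \ref{main} is proved in Section 2, and Theorem \ref{lower} in Section 3.

\section{Proof of Theorem \ref{main}}

\subsection{Outline of the proof}
We decompose the symbol of $T_\Om$, rather than its kernel, into atoms. These are Lipschitz functions supported in sectors. The first step is to show that atoms in disjoint sectors can be summed in $L^{1,\infty}$ without loss. As in \cite{L}, the main tool here is Seeger's estimate.

Suppose next that $|f|\le2^h$. We show that, modulo errors which are harmless for such $f$, the symbol is a sum of only $h^{O(1)}$ of these disjoint sums. Adding them in $L^{1,\infty}$ costs a factor $\log h$, which is the double logarithm in \eqref{loglog}.

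\subsection{Preliminaries}
For a function $m$ on the circle, let $m(D)$ be the operator with symbol $m(\xi/|\xi|)$. If $\Om=\sum_{k\ne0}c_ke^{ik\theta}$, then $T_\Om=m(D)$ with $m=2\pi\sum(-i)^{|k|}|k|^{-1}c_ke^{ik\theta}$. Therefore
\begin{equation}\label{der}
m'(\theta)=2\pi i\big(\Om_+(\theta-\pi/2)-\Om_-(\theta+\pi/2)\big),
\end{equation}
where $\Om_\pm=\frac12(\Om\pm i\widetilde\Om)$. In particular, $\|m'\|_{H^1}\le C\|\Om\|_{H^1}$ and $\|m'\|_{2}=2\pi\|\Om\|_{2}$.

A \emph{bump} on an arc $I$ with $|I|\le1$ is a Lipschitz function $a$ supported in $I$ with $|a'|\le1/|I|$. We call $m$ \emph{simple} if $m=\sum_I\gamma_Ia_I$, where the $a_I$ are bumps on arcs with pairwise disjoint interiors. We write $[m]$ for the infimum of $\sum|\gamma_I|$ over such representations.

Weak type estimates will be proved for $f\in L^1\cap L^2$, so they are preserved under uniform limits of symbols. We will use the Stein--Weiss inequality \cite{SW} in the form
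\begin{equation}\label{add}
\Big\|\sum_{j\ge1}u_j\Big\|_{1,\infty}\le C\sum_{j\ge1}(1+\log j)\|u_j\|_{1,\infty}.
\end{equation}
To see this at the level $3$, discard the sets $\{|u_j|>1\}$, bound the parts where $|u_j|\le j^{-2}$ pointwise, and estimate the remaining parts in $L^1$. Other levels follow by homogeneity.

\subsection{The key estimate}
Fix a smooth $\psi$ supported in $[1/2,2]$ with $\sum_j\psi(2^{-j}t)=1$ for $t>0$. Set $K_j(x)=\psi(2^{-j}|x|)\Om(x/|x|)|x|^{-2}$. The following is \cite[Lemmas 2.1 and 2.2]{S}, with the parameters chosen as in \cite[Section 2]{L}. It requires no cancellation of $\Om$.

\begin{lemma}\label{seeger}
Let $\Om\in L^\infty(S^1)$. Let $b_Q$ be functions of mean zero supported in pairwise disjoint dyadic squares $Q$, with $\|b_Q\|_1\le\mu|Q|$. Put $B_l=\sum_{\ell(Q)=2^l}b_Q$ and $b=\sum_Qb_Q$. Then for $s>3$ we have $\sum_jK_j*B_{j-s}=G_s+W_s$, where
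$$\|G_s\|_2^2\le C\|\Om\|_\infty^2\,2^{-s/2}\mu\|b\|_1,\qquad \|W_s\|_1\le C\|\Om\|_\infty\,2^{-s/4}\|b\|_1.$$
\end{lemma}

We need a form of the weak type $(1,1)$ in which the $L^2$ part remains localized in frequency. The use of the Calder\'on--Zygmund decomposition for such a purpose goes back to Bourgain \cite{B2}.

\begin{lemma}\label{key}
Let $a$ be a bump on an arc $\omega$, let $f\in L^1\cap L^2$ and $\mu>0$. Then $a(D)f=G+W+Z$, where $\widehat G$ is supported in the sector over $2\omega$, and
$$\|G\|_2^2\le C\mu\|f\|_1,\qquad\|W\|_1\le C\|f\|_1,\qquad|\{Z\ne0\}|\le C\|f\|_1/\mu.$$
\end{lemma}

\begin{proof}
The statement is invariant under area preserving linear maps. Such a map takes the sector over $\omega$ to $\{|\xi_2|\le\xi_1\}$, and the sector over $2\omega$ to a set containing $\{|\xi_2|\le2\xi_1\}$. It turns $a$ into a function of Lipschitz norm at most $C$. By \eqref{der}, we now have $a(D)=cI+T_\Om$ with $|c|+\|\Om\|_2\le C$.

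Let $P$ be a multiplier whose symbol is smooth, homogeneous of degree zero, equal to $1$ on $\{|\xi_2|\le\xi_1\}$ and supported in $\{|\xi_2|\le2\xi_1\}$. Then $a(D)=Pa(D)$.

Take the Calder\'on--Zygmund decomposition $f=g+b$, $b=\sum b_Q$, at height $\mu$. The series converges in $L^2$. Moving its tail into $g$, we may assume that it is finite, and we still have $\|g\|_2^2\le C\mu\|f\|_1$. For $\ell(Q)=2^l$ put $K^Q=\text{p.v.}\sum_{j\le l+3}K_j$. Then, in $L^2$,
$$a(D)f=a(D)g+cb+\sum_{s>3}\sum_jK_j*B_{j-s}+\sum_QK^Q*b_Q.$$
For each $s$, apply Lemma \ref{seeger} to $\Om\chi_{\{|\Om|\le2^{s/8}\}}$. The rest of $\Om$ has $L^1$ norm at most $C2^{-s/8}$, and we estimate its contribution trivially in $L^1$. Summing in $s$ gives
$$a(D)f=G'+W'+\sum_QK^Q*b_Q,$$
with $\|G'\|_2^2\le C\mu\|f\|_1$ and $\|W'\|_1\le C\|f\|_1$. We apply $P$ to this identity and treat the three terms in turn.

The function $PG'$ is put into $G$. For the second term, take the Calder\'on--Zygmund decomposition $W'=g'+b'$ at height $\mu$, and put $Pg'$ into $G$. Since $P$ has a smooth kernel, $Pb'$ has $L^1$ norm at most $C\|f\|_1$ outside a set of measure $C\|f\|_1/\mu$. So it contributes only to $W$ and $Z$.

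For the last term, let $k$ be the kernel of $P$. The kernel $K^Q$ is supported in $\{|y|\le2^{l+4}\}$ and has mean zero on circles. Hence, for $|x|>2^{l+5}$,
$$|k*K^Q(x)|\le\int|K^Q(y)|\,|k(x-y)-k(x)|\,dy\le C2^l|x|^{-3}.$$
It follows that $P(K^Q*b_Q)$ has $L^1$ norm at most $C\|b_Q\|_1$ outside $100Q$. We put this part into $W$, and the part on $100Q$ into $Z$.
\end{proof}

\subsection{Sums over disjoint arcs}
\begin{lemma}\label{simple}
If $m$ is simple, then $\|m(D)\|_{L^1\to L^{1,\infty}}\le C[m]$.
\end{lemma}

\begin{proof}
Let $m=\sum\gamma_Ia_I$ with $\sum|\gamma_I|\le1$. Cover the interior of each $I$ by Whitney arcs $\omega$ whose doubles lie in $I$ and have bounded overlap. Let $\eta_\omega$ be an associated smooth partition of unity. Since $a_I$ vanishes on $\partial I$, the product $\eta_\omega a_I$ is $C|\omega|/|I|$ times a bump on $\omega$. Thus
$$m=\sum_\omega\gamma_\omega a_\omega,\qquad\sum_\omega|\gamma_\omega|\le C,\qquad\sum_\omega\chi_{2\omega}\le C,$$
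and we may assume that the sum is finite.

Given $\alpha>0$, apply Lemma \ref{key} to $a_\omega$ with $\mu=\alpha/|\gamma_\omega|$. By Plancherel's theorem and the bounded overlap,
$$\Big\|\sum\gamma_\omega G_\omega\Big\|_2^2\le C\sum|\gamma_\omega|^2\|G_\omega\|_2^2\le C\alpha\|f\|_1.$$
Also $\|\sum\gamma_\omega W_\omega\|_1\le C\|f\|_1$ and $\sum|\{Z_\omega\ne0\}|\le C\|f\|_1/\alpha$. Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Splitting the symbol}
\begin{lemma}\label{split}
Let $m$ be the symbol of $T_\Om$, where $\|\Om\|_{H^1}\le1$. Let $h\ge2$ be an integer and $p=1+1/h$. Then
$$m=m_{\rm I}+m_{\rm II}+\sum_{i=1}^{n(h)}m_i,\qquad n(h)\le Ch^{C},$$
where $\|m_{\rm I}\|_\infty\le C2^{-h}$, $\|m_{\rm II}(D)\|_{L^p\to L^p}\le C$, and the $m_i$ are simple with $\sum_i[m_i]\le C$.
\end{lemma}

\begin{proof}
\emph{Step 1: dyadic arcs.} Integrate an atomic decomposition of $m'$. A partition of unity takes care of the constant term and of the atoms on long arcs. This represents $m$ as an $\ell^1$ sum of bumps on arcs of length at most $1/10$.

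Every such arc lies in an arc at most six times longer, taken either from the dyadic system of the circle or from its rotation by $2\pi/3$. We treat the two systems separately, merge the bumps belonging to the same arc, and put a small tail of the series into $m_{\rm I}$. It then suffices to consider a finite sum
$$m=\sum_I\lambda_Ia_I,\qquad\lambda_I>0,\qquad\sum_I\lambda_I\le1,$$
over dyadic arcs of one system.

\emph{Step 2: chains.} Set $\Lambda(I)=\sum_{J\subset I}\lambda_J$. The terms with $\Lambda(I)\le2^{-h}$ add up to at most $2^{-h}$ at each point, and we put them into $m_{\rm I}$. Each remaining arc belongs to one of the families
$$\mathcal L_l=\{I:2^{-l-1}<\Lambda(I)\le2^{-l}\},\qquad0\le l<h.$$
An arc of $\mathcal L_l$ cannot contain two disjoint arcs of $\mathcal L_l$. Hence $\mathcal L_l$ is a union of chains $c$, each totally ordered by inclusion, whose largest arcs $I_c$ are pairwise disjoint. Let $w_c=\sum_{I\in c}\lambda_I$, so that the sum of $w_c$ over all chains of all levels is at most $1$. Let $\theta_c$ be an interior point of the smallest arc of $c$.

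Fix a chain, and identify $I_c$ with an interval of the line. Let $\phi$ be smooth, supported in $[-1/2,1/2]$ and equal to $1$ on $[-1/4,1/4]$. Put
$$\phi_k(\theta)=\phi(2^k(\theta-\theta_c)),\qquad\eta_k=\phi_k-\phi_{k+1}.$$
Then $\eta_k$ is supported where $2^{-k-3}\le|\theta-\theta_c|\le2^{-k-1}$, and $\sum_k\eta_k=1$ away from $\theta_c$.

For $I\in c$, define $k(I)$ by $2^{-k(I)}\le\operatorname{dist}(\theta_c,\partial I)<2^{1-k(I)}$, and write
$$a_I=a_I(\theta_c)\phi_{k(I)}+\tilde a_I.$$
Since $|a_I(\theta_c)|\le2^{1-k(I)}/|I|$, the function $\tilde a_I$ is $C$ times a bump on $I$. Moreover, $\tilde a_I(\theta_c)=0$.

\emph{Step 3: the terms $\tilde a_I$.} The product $\eta_k\tilde a_I$ has Lipschitz constant at most $C/|I|$, and it vanishes unless $2^{-k-3}\le|I|$. The set $I_c\cap\{2^{-k-3}\le|\theta-\theta_c|\le2^{-k-1}\}$ consists of at most two arcs. On each of them, $\eta_k\sum_{I\in c}\lambda_I\tilde a_I$ is a bump multiplied by at most
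$$C\sum_{I\in c,\ |I|\ge2^{-k-3}}\lambda_I\frac{2^{-k}}{|I|}.$$
The sum of these coefficients over $k$ is at most $Cw_c$.

For fixed $l$ and fixed parity of $k$, all these arcs, coming from all chains of $\mathcal L_l$, have disjoint interiors. So the terms $\tilde a_I$ produce $2h$ simple symbols, of total norm at most $C$.

\emph{Step 4: the terms $\phi_k$.} What is left of the chain is $\sum_k\beta_k\phi_k$ with $\sum|\beta_k|\le w_c$. Splitting it into four parts, we may assume that $\beta_k\ge0$. Let $w=\sum\beta_k$, which we may take positive, and let $N$ be an integer to be chosen. For $1\le i\le N$, let $k_i$ be the least $k$ such that $\sum_{k'\le k}\beta_{k'}\ge iw/N$. Summation by parts gives
$$\sum_k\beta_k\phi_k=\frac wN\sum_{i=1}^N\phi_{k_i}+\sum_ke_k\eta_k,\qquad|e_k|\le\frac wN.$$

Each $\phi_{k_i}$ is $C$ times a bump on a subarc of $I_c$. Hence, for fixed $l$ and $i$, the sum of $\frac wN\phi_{k_i}$ over the chains of $\mathcal L_l$ is simple. We obtain at most $4hN$ simple symbols, of total norm at most $C$.

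Finally, $e=\sum e_k\eta_k$ is supported in $\{|\theta-\theta_c|\le1/4\}$, and it satisfies $|\theta-\theta_c|^j|e^{(j)}(\theta)|\le Cw/N$ for $j\le2$. After a rotation taking $\theta_c$ to $0$, this gives $|\xi^\gamma\partial_\xi^\gamma e|\le Cw/N$ for $\gamma\in\{0,1\}^2$. By the Marcinkiewicz multiplier theorem \cite[Section 6.2]{G}, there is an absolute constant $A$ such that
$$\|e(D)\|_{L^p\to L^p}\le C(p-1)^{-A}w/N.$$
Take $N=\lceil h^A\rceil$, and let $m_{\rm II}$ be the sum of all the functions $e$.
\end{proof}

\subsection{Proof of part (i)}
We may assume that $f$ is bounded and compactly supported. By homogeneity, it is enough to prove that for some absolute $C_0$,
\begin{equation}\label{goal}
|\{|T_\Om f|>C_0\}|\le C\int|f|\log\log(e^e+|f|).
\end{equation}
Let $h_k=2^{2^k}$. Put $f_0=f\chi_{\{|f|\le4\}}$, and $f_k=f\chi_{\{2^{h_{k-1}}<|f|\le2^{h_k}\}}$ for $k\ge1$. The integral in \eqref{goal} is comparable to $\sum_k2^k\|f_k\|_1$. The term $f_0$ is handled by $\|T_\Om f_0\|_2^2\le C\|f_0\|_1$.

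For $k\ge1$, apply Lemma \ref{split} with $h=h_k$. The functions $u_k=m_{\rm I}(D)f_k$ and $v_k=m_{\rm II}(D)f_k$ satisfy
$$\|u_k\|_2^2\le C2^{-h_k}\|f_k\|_1,\qquad\|v_k\|_p^p\le C\|f_k\|_p^p\le C\|f_k\|_1.$$
Consequently,
$$\int_{|u_k|>2^{-k}}|u_k|+\int_{|v_k|>2^{-k}}|v_k|\le C\big(2^{k-h_k}+2^{k/h_k}\big)\|f_k\|_1\le C\|f_k\|_1.$$
The remaining parts of all the $u_k$ and $v_k$ add up to at most $2$ pointwise. So these terms satisfy \eqref{goal}.

It remains to add the functions $m_i(D)f_k$. Enumerate them in order of increasing $k$. Those coming from $f_k$ receive indices $j$ with $\log j\le C2^k$. By Lemma \ref{simple} and \eqref{add}, their total sum has $L^{1,\infty}$ norm at most $C\sum_k2^k\|f_k\|_1$. This proves \eqref{goal}. \qed

\subsection{Proof of part (ii)}
By symmetry, we may assume that $\Om=\Om_+$. By \eqref{der}, $m$ is the boundary value of a function $M$, continuous in the closed disc, such that $M'$ belongs to the analytic Hardy space $H^1$ and has boundary values in $L\log\log L$.

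Let $M^*$ be the nontangential maximal function of $M'$, and set $O_k=\{M^*>2^k\}$. Since $(M^*)^{1/2}$ is dominated by the Hardy--Littlewood maximal function of $|M'|^{1/2}$, we have $M^*\in L\log\log L$. This means that
\begin{equation}\label{Ok}
\sum_{k\ge1}2^k|O_k|(1+\log k)<\infty.
\end{equation}

Fix $k_0\ge1$ with $|O_{k_0}|\le1$, and let $k\ge k_0$. Two points outside $O_k$ can be joined inside their Stolz regions by a path of length comparable to their distance. Hence $m$ is Lipschitz on the complement of $O_k$, with constant $C2^k$. Extend it linearly across the components of $O_k$, and call the result $m_k$.

Then $m_k\to m$ uniformly, and $m_{k_0}$ is a finite linear combination of bumps. The difference $m_{k+1}-m_k$ vanishes outside $O_k$. On each component $I$ of $O_k$ it is $C2^k|I|$ times a bump. Thus it is simple, with $[m_{k+1}-m_k]\le C2^k|O_k|$. The result follows from Lemma \ref{simple}, \eqref{add} and \eqref{Ok}. \qed

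\section{Proof of Theorem \ref{lower}}
We will build averages of $2^D$ martingale transforms on a torus, each taken in a different order of the variables, which map a function of norm $1$ in $L^1$ to a function of size $\sqrt D$. The recursion is inspired by Ornstein's counterexample \cite{O} to the $L^1$ maximal theorem for self-adjoint Markov operators, in the form given by Tao \cite{T}. The passage from the torus to $\R^n$ by lacunary frequencies follows Bourgain \cite{B1} and Geiss, Montgomery-Smith and Saksman \cite{GMS}.

\subsection{A reduction to the torus}
Let $u\perp\mathbf e_n$ be a unit vector and $0<\rho\le1$. Let $\xi^\perp$ denote the component of $\xi$ orthogonal to $u$, and set
$$m_{u,\rho}(\xi)=\frac{\rho^2\xi_n^2}{(\xi\cdot u)^2+\rho^2|\xi^\perp|^2}.$$
This symbol is smooth and homogeneous. Hence $m_{u,\rho}(D)=cI+T_\Om$, where $0\le c\le1$ and $\Om$ is smooth, even and of mean zero. We claim that $\|\Om\|_{H^1}\le C_n$.

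Indeed, rescaling the kernel of $\xi_n^2/|\xi|^2$ gives
$$|\Om(\theta)|\le C\rho^{1-n}(1+|\theta^\perp|/\rho)^{-n}.$$
Fix one of the hemispheres centered at $\pm u$. As $\Om$ is even, its integral over this hemisphere is zero. For $j\ge0$, let $B_j$ be the cap $\{|\theta^\perp|<2^j\rho\}$ in the hemisphere, and put $\Om_j=(\Om-\frac1{|B_j|}\int_{B_j}\Om)\chi_{B_j}$ and $\Om_{-1}=0$. We have $|\int_{B_j}\Om|\le C2^{-j}$, so $\Om_j-\Om_{j-1}$ is $C2^{-j}$ times an atom. These differences add up to $\Om$ on the hemisphere, which proves the claim.

Below, $\Prob$ denotes the Haar measure on a torus.

\begin{lemma}\label{transfer}
Let $\T$ be a multiplier on $\mathbb T^d$ with symbol $\mathfrak m$, where $\mathfrak m(0)=0$. For $R>1$, let $\Xi_R:\Z^d\to\R^n$ be additive, and let $m_R$ be a finite average of symbols $m_{u,\rho}$. Assume that for all $\nu\ne0$ and $\zeta\in\R^n$,
\begin{equation}\label{limit}
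|\Xi_R\nu|\to\infty,\qquad m_R(\Xi_R\nu+\zeta)\to\mathfrak m(\nu)\qquad(R\to\infty).
\end{equation}
Let $F\ge0$ be bounded and of mean $1$, with $\Prob(|\T F|>4r)\ge3/4$ for some $r\ge100$. Then there are a smooth $\Om$, with $\|\Om\|_{H^1}\le C_n$ and $\|T_\Om\|_{L^2\to L^2}\le1$, and a function $f$ supported in $Q=[0,1]^n$, such that
$$\|f\|_1\le3,\qquad\|f\|_\infty\le\|F\|_\infty,\qquad|\{|T_\Om f|>r\}|\ge1/2.$$
\end{lemma}

\begin{proof}
Let $q$ be a Fej\'er mean of $F-1$, so close to it in $L^2$ that $\Prob(|\T q|>3r)>0.7$. Then $\widehat q(0)=0$, $\|q\|_1\le2$ and $\|q\|_\infty\le\|F\|_\infty$.

Define $\Theta_R:\R^n\to\mathbb T^d$ by $\nu\cdot\Theta_R(x)=\Xi_R\nu\cdot x$, and set $f=\chi_Q\cdot(q\circ\Theta_R)$. By Weyl's criterion, the distribution of $\Theta_R$ on $Q$ tends weakly to $\Prob$. So for large $R$ we have $\|f\|_1\le3$, and $|\T q\circ\Theta_R|>3r$ on a subset of $Q$ of measure at least $0.7$.

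For each $\nu\ne0$, dominated convergence gives
$$\int|m_R(\Xi_R\nu+\zeta)-\mathfrak m(\nu)|^2\,|\widehat{\chi_Q}(\zeta)|^2\,d\zeta\to0.$$
Hence $m_R(D)f-\chi_Q\cdot(\T q\circ\Theta_R)\to0$ in $L^2$, and $|\{|m_R(D)f|>2r\}|\ge0.6$ for large $R$. It remains to note that $m_R(D)=cI+T_\Om$ with $0\le c\le1$, and that $|\{|f|>r\}|\le0.03$.
\end{proof}

\subsection{Ordered variables}
Suppose that the coordinates of a torus are given distinct \emph{speeds}, and that each is declared \emph{active} or \emph{passive}. Let $P$ be the projection onto those nonconstant characters whose fastest variable is active.

Divide the variables into consecutive blocks $\mathcal K_1,\mathcal K_2,\dots$, from fast to slow. Let $E_i$ be integration in the variables of $\mathcal K_i$, and let $P_i$ be the projection defined as above in these variables alone. Checking on characters, we find
\begin{equation}\label{block}
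P=P_1+P_2E_1+P_3E_1E_2+\cdots.
\end{equation}
For a block consisting of one variable, $P_i=I-E_i$ if it is active, and $P_i=0$ otherwise. In particular, $P$ is a martingale transform. By Burkholder's theorem \cite{Bu}, it is of weak type $(1,1)$ with an absolute constant.

From now on, $D$ is a large integer, and
$$\ep=\frac1{100D},\qquad M=\lceil\ep^{-1}\log(100D)\rceil,\qquad\kappa=1-\frac\ep2.$$

\begin{lemma}\label{walk}
Let $\eta:\{0,1\}^2\to[-1,1]$ satisfy $\ep/2\le|\eta(0,0)|\le\ep$. Let $W_{0,M}=0$. For $1\le l\le D$, let $W_{l,0}=0$, and for $1\le i\le M$ let $W_{l,i}$ have the law of
\begin{equation}\label{rec}
(1-x^+)(1-x^-)W'+\kappa(x^+W^++x^-W^-)+\eta(x^+,x^-).
\end{equation}
Here $W'$ has the law of $W_{l,i-1}$, each of $W^\pm$ has the law of $W_{l-1,M}$, and $x^\pm$ are independent Bernoulli variables of mean $\ep$, jointly independent of $(W',W^+,W^-)$. Then $\Prob(|W_{D,M}|\le c\sqrt D)\le1/10$ for an absolute $c>0$.
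\end{lemma}

\begin{proof}
Unfold \eqref{rec}, starting from $i=M$, until the first step at which $(x^+,x^-)\ne(0,0)$. The probability that there is no such step, or that $x^+=x^-=1$ at this step, is at most $(1-\ep)^{2M}+\ep\le1/(50D)$.

Thus the law of $W_{l,M}$ is within $1/(50D)$, in total variation, of that of an independent sum $\kappa W_{l-1,M}+X$, where
$$X=(J-1)\eta(0,0)+\eta(Y).$$
Here $J$ is geometric with parameter $2\ep-\ep^2$, and $Y$ is independent of $J$ and uniform on $\{(1,0),(0,1)\}$. Therefore $W_{D,M}$ is within $1/50$ of $\sum_{l<D}\kappa^lX_l$, where the $X_l$ are independent copies of $X$.

The variance of $X$ is bounded below, and its third absolute moment is bounded above, by absolute constants. Also $1/2\le\kappa^l\le1$. The Berry--Esseen theorem now gives the result.
\end{proof}

\subsection{The construction in the plane}\label{plane}
Let $\delta=(5M)^{-D}/100$. Some of the variables below are called \emph{hidden}. The \emph{bit} of a variable $t\in\mathbb T$ is $\chi_{[0,\delta)}(t)$ if it is hidden, and $\chi_{[0,\ep)}(t)$ otherwise.

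Let $S$ be a finite set of nonnegative integers. A \emph{configuration} over $S$ consists of finitely many variables with integer labels $(a_k,b_k)$, together with a function $F\ge0$ of their bits. We require that $F$ has mean $1$ and vanishes when all hidden bits are $0$. We also require that, for each $s\in S$, the numbers $a_k$ and $b_k+s$ are all distinct.

For $s\in S$, give the $k$-th variable the speed $\max(a_k,b_k+s)$, and call it active if $a_k>b_k+s$. Let $P_s$ be the resulting projection, and let $\T$ be the average of $P_s$ over $S$. The function $\T F$ depends only on the bits. Let $W_F$ be its value when the hidden bits are set to $0$. Adding one constant to all the $a_k$ and $b_k$ changes none of these objects.

The \emph{trivial} configuration has a single hidden variable, with label $(0,1)$, and $F=\delta^{-1}\chi_{[0,\delta)}$. Here $W_F=0$.

Suppose that $g$ is a configuration over $S'$. Let $B\ge1$ be an integer bounding the absolute values of its labels and of the elements of $S'$. Put $L=5B$ and $S=S'\cup(S'+6L)$. Given a configuration $F$ over $S$, we define a new configuration over $S$ by
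$$F^\sharp=(1-x^+)(1-x^-)F+\frac{2-\ep}{\ep}\,x^+x^-g(y^+)g(y^-).$$
Here $x^\pm$ are the bits of two new variables, which are not hidden, and $y^\pm$ are two new copies of the variables of $g$. The mean of $F^\sharp$ is $(1-\ep)^2+(2-\ep)\ep=1$.

The labels of the new variables are listed below. The last two columns give the pair $(a,b+s)$ in units of $L$, up to an error of at most $2B<L/2$ in each entry.
$$\begin{array}{c|c|c|c}
&\text{label}&s\in S'&s\in S'+6L\\ \hline
y^-&\text{as in }g&(0,0)&(0,6)\\
y^+&\text{as in }g,\text{ plus }(3L,-3L)&(3,-3)&(3,3)\\
x^-&(-2L,-L)&(-2,-1)&(-2,5)\\
x^+&(L,-4L)&(1,-4)&(1,2)
\end{array}$$
To the labels of $F$ we add a constant so large that all its numbers $a_k$ and $b_k+s$ exceed those in the table. The distinctness requirement is then satisfied.

We compute $P_sF^\sharp$ by \eqref{block}, at points where all hidden bits vanish. At such points $g(y^\pm)=0$. The variables of $F$ come first, and they contribute $(1-x^+)(1-x^-)P_sF$. Integrating them out replaces $F$ by $1$.

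If $s\in S'$, the remaining blocks come in the order $y^+,x^+,y^-,x^-$, with $x^+$ active and $x^-$ passive. The contribution of $y^+$ contains the factor $g(y^-)$, so it vanishes. For the same reason, $x^+$ contributes only $-(x^+-\ep)(1-x^-)$. After integration in $y^+$ and $x^+$, the function becomes $(1-\ep)(1-x^-)+(2-\ep)x^-g(y^-)$. So $y^-$ contributes $(2-\ep)x^-(P_sg)(y^-)$.

If $s=s'+6L$, the order is $y^-,x^-,y^+,x^+$, and the variables of $y^-$, $x^-$ and $x^+$ are passive. The block $y^+$ contributes $(2-\ep)x^+(P_{s'}g)(y^+)$.

Averaging over $s$, we obtain
\begin{align*}
W_{F^\sharp}={}&(1-x^+)(1-x^-)W_F+\kappa\big(x^+W_g(y^+)+x^-W_g(y^-)\big)\\
&-\tfrac12(x^+-\ep)(1-x^-).
\end{align*}
This has the form \eqref{rec}, with $\eta(0,0)=\ep/2$.

Let $F_0$ be the trivial configuration over $\{0\}$. To define $F_l$, take $g=F_{l-1}$ and apply the operation $\sharp$ exactly $M$ times, starting from the trivial configuration over $S$.

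The configuration $F_D$ has at most $(5M)^D$ variables, so all its hidden bits vanish with probability at least $0.99$. By Lemma \ref{walk},
$$\Prob(|\T F_D|>c\sqrt D)\ge3/4.$$
Furthermore, $\|F_l\|_\infty\le\max(\delta^{-1},2\ep^{-1}\|F_{l-1}\|_\infty^2)$, which yields
\begin{equation}\label{size2}
\log\log\|F_D\|_\infty\le CD.
\end{equation}

It remains to verify \eqref{limit}. We may assume that all labels are positive. Assign to the $k$-th variable the frequency $(R^{b_k},R^{a_k})$, and let $m_R$ be the average of $m_{\mathbf e_1,R^{-s}}$ over $s\in S$.

Let $\nu\ne0$, and let $a$ and $b$ be the maxima of $a_k$ and $b_k$ over the support of $\nu$. Then $\xi=\Xi_R\nu+\zeta$ satisfies $|\xi_1|\asymp R^b$ and $|\xi_2|\asymp R^a$ as $R\to\infty$. So $m_{\mathbf e_1,R^{-s}}(\xi)$ tends to $1$ if $a>b+s$, and to $0$ otherwise. This limit is the symbol of $P_s$.

\subsection{The construction in higher dimensions}\label{higher}
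The product $g(y^+)g(y^-)$ makes $F_D$ doubly exponentially large. For $n\ge3$, we can replace the independent copies by linearly related ones, at a much smaller cost. In this subsection, $\delta=D^{-5}$ and $\chi=\chi_{[0,\ep)}$.

For each word $k\in\{1,\dots,M\}^l$, $1\le l\le D$, introduce variables $\alpha_k$ and $\beta_{k,1},\dots,\beta_{k,l}$ in $\mathbb T$. Set
\begin{align*}
\Delta_k&=\prod_{j<l}\delta^{-1}\chi_{[0,\delta)}(\beta_{k,j}),\\
A_k&=\Delta_k\,(1-\chi(\alpha_k))(1-\chi(\alpha_k-\beta_{k,l})),\\
B_k&=\Delta_k\,\frac{2-\ep}{\ep}\,\chi(\alpha_k)\chi(\alpha_k-\beta_{k,l}).
\end{align*}
The functions $A_k$ and $B_k$ have disjoint supports, and $A_k+B_k$ has mean $1$.

Put $F_{k,M}=1$ for words $k$ of length $D$. For shorter words, including the empty one, put $F_{k,0}=1$ and
\begin{equation}\label{tree}
F_{k,i}=A_{ki}F_{k,i-1}+B_{ki}F_{ki,M}\qquad(1\le i\le M),
\end{equation}
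where $ki$ is the word $k$ followed by $i$. All these functions have mean $1$. Let $F=F_{\emptyset,M}$. At each point where it is nonzero, $F$ is a product of at most $MD$ factors $A_k$ or $B_k$. Hence
\begin{equation}\label{size3}
\log\|F\|_\infty\le MD\log(2\ep^{-1}\delta^{-D})\le CD^3\log^2D.
\end{equation}

Choose $G$ and intervals $J_k=[c_k,d_k]\subset(0,G)$ as follows. For each $k$, the intervals $J_{k1},\dots,J_{kM}$ are disjoint and listed from right to left. If $k\ne\emptyset$, they lie in the interior of $J_k$.

For $\sigma\in\{0,1\}^D$ and $k$ of length $l$, put
$$\theta_k^\sigma=\alpha_k-\sum_{j\le l}\sigma_j\beta_{k,j}.$$
The variables $\theta_k^\sigma$ and $\beta_{k,j}$ form a new system of coordinates on the torus. Declare $\theta_k^\sigma$ active, with speed $c_k$. Declare $\beta_{k,j}$ passive, with speed $d_k+(l-j)G$. Let $P_\sigma$ be the resulting projection, and let $\T$ be the average of $P_\sigma$ over $\sigma$.

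\emph{Removing the factors $\Delta_k$.} Define $A_k^\sigma$ and $B_k^\sigma$ by deleting $\Delta_k$ from $A_k$ and $B_k$, and replacing $\alpha_k$ by $\alpha_k-\sum_{j<l}\sigma_j\beta_{k,j}$. Let $F^\sigma_{k,i}$ and $F^\sigma$ be obtained from them by \eqref{tree}.

The variables $\beta_{k,j}$ with $j<l$ are passive and faster than all the others. Hence $P_\sigma F=P_\sigma\tilde F^\sigma$, where $\tilde F^\sigma$ is obtained by integrating them out in the new coordinates. This integration replaces $A_k$ and $B_k$ by averages of translates of $A_k^\sigma$ and $B_k^\sigma$, the translations being in $\theta_k^\sigma$ and of size at most $D\delta$. These averages differ from $A_k^\sigma$ and $B_k^\sigma$ by at most $CD\delta$ in $L^1$.

Induction along \eqref{tree} now gives $\|\tilde F^\sigma-F^\sigma\|_1\le CMD^2\delta$. By Burkholder's theorem and \eqref{add},
\begin{equation}\label{err}
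\Big\|\T F-2^{-D}\sum_\sigma P_\sigma F^\sigma\Big\|_{1,\infty}\le CMD^3\delta\le1.
\end{equation}

\emph{The recursion.} Let $k$ have length $l<D$, and let $\tau=(\sigma_1,\dots,\sigma_l)$. Let $x^-$ and $x^+$ be the values of $\chi(\theta_{ki}^\sigma)$ for $\sigma_{l+1}=0$ and $\sigma_{l+1}=1$. These depend on $\sigma$ only through $\tau$, and they are independent Bernoulli variables of mean $\ep$. Write $x=\chi(\theta^\sigma_{ki})$. We have
$$F^\sigma_{k,i}=(1-x^+)(1-x^-)F^\sigma_{k,i-1}+\frac{2-\ep}{\ep}\,x^+x^-F^\sigma_{ki,M}.$$
From fast to slow, the relevant blocks are: the variables of $F^\sigma_{k,i-1}$; the passive variable $\beta_{ki,l+1}$; the variables of $F^\sigma_{ki,M}$; and the active variable $\theta^\sigma_{ki}$. After integration in the first two blocks, the function becomes $(1-\ep)(1-x)+(2-\ep)xF^\sigma_{ki,M}$. After the third, it becomes $1-\ep+x$. Thus \eqref{block} gives
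$$P_\sigma F^\sigma_{k,i}=(1-x^+)(1-x^-)P_\sigma F^\sigma_{k,i-1}+(2-\ep)xP_\sigma F^\sigma_{ki,M}+x-\ep.$$

Average this identity over all $\sigma$ extending $\tau$. The law of the resulting function depends only on $D-l$ and $i$. It satisfies \eqref{rec} with $\eta=\frac12(x^++x^-)-\ep$. By Lemma \ref{walk} and \eqref{err}, after decreasing $c$,
$$\Prob(|\T F|>c\sqrt D)\ge3/4.$$

\emph{The frequencies.} Put $\rho=R^{-(D+1)G}$ and $v_\sigma=\sum_j\sigma_jR^{-jG}$. Let $u_\sigma$ be the unit vector in the direction of $\mathbf e_1+v_\sigma\mathbf e_2$, and let $m_R$ be the average of $m_{u_\sigma,\rho}$ over $\sigma$. For $k$ of length $l$, assign frequencies by
$$\alpha_k\mapsto R^{d_k+lG}\mathbf e_2+\rho^{-1}R^{c_k}\mathbf e_n,\qquad\beta_{k,j}\mapsto R^{d_k+(l-j)G}\mathbf e_1.$$
For all these frequencies, $\rho\xi_1$ and $\rho\xi_2$ tend to $0$. The frequency of $\theta_k^\sigma$ satisfies
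$$\xi_1+v_\sigma\xi_2=\sum_{j>l}\sigma_jR^{d_k+(l-j)G}\to0,\qquad\rho\xi_n=R^{c_k}.$$
The frequency of $\beta_{k,j}$ satisfies $\xi_1+v_\sigma\xi_2=R^{d_k+(l-j)G}$ and $\xi_n=0$.

All speeds are positive and distinct. It follows that $m_{u_\sigma,\rho}(\Xi_R\nu+\zeta)$ tends to $1$ if the fastest variable of $\nu$, in the coordinates associated with $\sigma$, is active, and to $0$ otherwise. It also follows that $|\Xi_R\nu|\to\infty$. This proves \eqref{limit}.

\subsection{End of the proof}
For each large $D$, Lemma \ref{transfer} provides a smooth $\Om_D$ and a function $f_D$ supported in $Q$, such that
$$\|f_D\|_1\le3,\qquad|\{|T_{\Om_D}f_D|>c\sqrt D\}|\ge1/2.$$
By \eqref{size2} and \eqref{size3}, $\Psi(\|f_D\|_\infty)$ is at most $CD$ when $n=2$, and at most $CD^3\log^2D$ when $n\ge3$.

Set $\Om=\sum_j\Om_{D_j}/\log D_j$, where the sequence $D_j$ grows so fast that:
\begin{enumerate}
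\item[(a)] $\sum_j1/\log D_j<\infty$, so that $\Om\in H^1$;
\item[(b)] the operator with the smooth kernel $\sum_{i<j}\Om_{D_i}/\log D_i$ has weak type $(1,1)$ norm at most $\log D_j$;
\item[(c)] $\|f_{D_j}\|_2\sum_{i>j}1/\log D_i\le1$.
\end{enumerate}
Let $\alpha_j=c\sqrt{D_j}/(3\log D_j)$. For large $j$,
$$|\{|T_\Om f_{D_j}|>\alpha_j\}|\ge\frac12-\frac{3\log D_j}{\alpha_j}-\frac1{\alpha_j^2}\ge\frac14.$$
On the other hand, the right-hand side of \eqref{phi} is at most $3C\alpha_j^{-1}\Psi(\|f_{D_j}\|_\infty)^\beta$. This tends to zero if $n=2$ and $\beta<1/2$, and also if $n\ge3$ and $\beta<1/6$. Theorem \ref{lower} is proved. \qed

\begin{remark}
The gap in the plane comes from a single step. The upper bound adds $N$ operators by \eqref{add}, at the cost $\log N$. The example of Section \ref{plane}, where $N=2^D$, shows that a cost $\sqrt{\log N}$ does occur. We conjecture that \eqref{loglog} remains true with the square root of the double logarithm.

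Our proof of \eqref{loglog} does not extend to the maximal truncations of $T_\Om$. Also, for $n\ge3$ we do not know whether \eqref{phi} holds for all $\Om\in H^1$ with $\Psi(t)=\log(e+t)$ and some $\beta<1$.
\end{remark}

\end{document}
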